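\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\fg}{\mathfrak g}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title{Zero eigenvalues of twisted Dirac operators}
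\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in dimension at least three the kernel of a twisted Dirac operator is generically as small as index theory allows. It is enough to vary the metric, with an arbitrary connection held fixed, or to vary the connection, with an arbitrary metric held fixed. We also obtain a version for square-integrable harmonic spinors on infinite coverings.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In \cite{Hi}, Hitchin discovered that the number of harmonic spinors on a closed spin manifold depends on the metric. The index theorem bounds this number from below, and generic metrics attain the bound. This was proved by Maier \cite{Ma} in dimensions up to four, by B\"ar and Dahl \cite{BD} for a class containing the simply connected manifolds of higher dimension, and by Ammann, Dahl and Humbert \cite{ADH1,ADH2} in general. For Dirac operators coupled to a vector bundle there are two such problems, since one can vary either the metric or the connection. We solve both in all dimensions $n\geq3$.

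Throughout, $M$ is closed, connected and oriented, of dimension $n\geq 3$, and all data are smooth. In this section $M$ is also spin. Let $E$ be a Hermitian bundle with a unitary connection $A$, and let $h(g,A)$ be the complex dimension of the space of $E$-valued harmonic spinors for the metric $g$. Put $\ind E=\int_M\hat A(TM)\,\mathrm{ch}(E)$, which is zero for odd $n$.

Since $h$ is additive over parallel direct sums, it is enough to consider irreducible holonomy representations. If the representation is of real type and $n\equiv1,2\pmod 8$, or of quaternionic type and $n\equiv5,6\pmod 8$, there is a mod $2$ index $\alpha\in\{0,1\}$. We then put $h_{\min}=\alpha$ for odd $n$ and $h_{\min}=2\alpha$ for even $n$. In all other cases we put $h_{\min}=|\ind E|$. Index theory gives $h(g,A)\geq h_{\min}$.

\begin{theorem}\label{thm:metric}
Let $A$ be any connection with irreducible holonomy. Then $h(g,A)=h_{\min}$ for an open and dense set of metrics $g$.
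\end{theorem}

\begin{theorem}\label{thm:connection}
Let $g$ be any metric. Then $h(g,A)=|\ind E|$ for an open and dense set of unitary connections $A$ on $E$.

More generally, let $E$ be associated to a principal bundle with compact connected structure group by a nontrivial irreducible representation, and define $h_{\min}$ using the type of that representation. Then $h(g,A)=h_{\min}$ for an open and dense set of connections on the principal bundle.
\end{theorem}

Thus a generic unitary gauge field has no zero modes in odd dimensions, and zero modes of at most one chirality in even dimensions.

\begin{remark}
Both statements are cases of Theorem \ref{thm:main}, in which $M$ need not be spin. For example, fix a spin$^c$ structure and any connection with nontrivial holonomy on its determinant line. Then for generic $g$ the dimension of the kernel is the absolute value of the index.
\end{remark}

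The problem solved by Theorem \ref{thm:connection} was raised by Anghel \cite{An}, who obtained generic vanishing in dimensions up to four. Maier \cite{Ma} considered spin$^c$ operators with a fixed connection and a generic metric, and found upper bounds, with a complete answer for surfaces. Dirac operators along maps from surfaces were studied by Wittmann \cite{Wi}. For the trivial connection on a line bundle, Theorem \ref{thm:metric} is the theorem of \cite{ADH1}. That proof rests on surgery and spin bordism, neither of which is used here. To our knowledge, the general case of Theorem \ref{thm:metric} was open in every dimension $n\geq3$, and Theorem \ref{thm:connection} was open for $n\geq5$ even for line bundles.

Our starting point is the proof by Gover, Hassannezhad, Jakobson and Levitin \cite{GHJL} that the conformal Laplacian is generically invertible. If the kernel cannot be made smaller, then the variation of the operator, compressed to the kernel, vanishes. This is a pointwise quadratic identity for null solutions, which one refutes by a local argument. For Dirac operators the first variation is not enough: it vanishes on parallel spinors, for instance. We use the variations of all orders, in rapidly oscillating directions. The resulting identities are rational in the frequencies, and their highest poles are single Clifford products.

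Several ingredients have precedents. Chen, Kao and Lien \cite{CKL} use the second variation at a local minimum of the nullity for the Branson--Gover operators. Passing from a quadratic relation among solutions to its leading Taylor term is part of Wendl's method \cite{We}, developed in \cite{DW} and applied to scalar operators with finite symmetry by Morozov and Shelukhin \cite{MS}. Isolating one term of a perturbation series by making all its internal momenta null is a familiar device in the theory of scattering amplitudes.

The method also applies when zero is not isolated in the spectrum. Let $\wt M\to M$ be a connected normal covering with group $\Gamma$, and let $H_g$ be the space of complex $L^2$ harmonic spinors of the lifted metric. Atiyah's theorem \cite{At} gives $\dim_\Gamma H_g\geq|\hat A(M)|$, where $\hat A(M)=0$ unless $4$ divides $n$. In Section \ref{sec:covers} we prove the following converse.

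\begin{theorem}\label{thm:L2}
Suppose that $n\equiv0,3\pmod4$, or that $\Gamma\neq\{1\}$ and every nontrivial conjugacy class of $\Gamma$ is infinite. Then $\dim_\Gamma H_g=|\hat A(M)|$ for a residual set of metrics $g$ on $M$.
\end{theorem}

In particular, on a closed oriented $3$-manifold with a generic metric, neither the universal covering nor any finite covering carries a nonzero $L^2$ harmonic spinor for the lifted spin structure. An example at the end of the paper shows that some hypothesis is needed, even for infinite $\Gamma$.

\section{The space of twisted Dirac operators}\label{sec:space}

We work over $\R$, so that all dimensions and all types of representation are treated together. See \cite{LM} for background.

Let $\Cl=\Cl^0\oplus\Cl^1$ be the Clifford algebra of $\R^n$, with $v^2=-|v|^2$. We identify its elements with left multiplication operators. Let $G\subset O(r)$ be a compact group containing $-1$, with Lie algebra $\fg$. Let $\cB\subset\mathrm{End}(\R^r)$ be the linear span of $G$, and let $\cB'$ be its commutant. The commutant of $\cB'$ is $\cB$.

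Fix a principal bundle $Q$ with group $(\Spin(n)\times G)/\{\pm(1,1)\}$, such that $Q/G$ is the oriented orthonormal frame bundle of $M$. Then $P=Q/\Spin(n)$ is a principal $G/\{\pm1\}$-bundle. As with spin structures, $Q$ extends to a double cover of $\mathrm{Fr}^+\times_MP$, where $\mathrm{Fr}^+$ consists of all oriented frames, and so makes sense for every metric.

A metric $g$ and a connection $A$ on $P$ define a Dirac operator $D_{g,A}$ on the graded bundle $W$ associated to $\Cl\otimes\R^r$. It is odd and self-adjoint. It commutes with the algebra $\cA$ generated by $\cB'$ and by \emph{right} Clifford multiplication. By Aronszajn's theorem \cite{Ar}, a solution of a Dirac equation on a connected manifold is zero if it vanishes to infinite order at one point.

By a \emph{module} we mean a finite-dimensional graded $*$-representation of $\cA$, such as $\ker D_{g,A}$.

\begin{definition}
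For a module $\cH$, let $\cS(\cH)$ be the space of odd symmetric endomorphisms commuting with $\cA$. Call $\cH$ \emph{split} if $\cS(\cH)$ contains an involution. The \emph{index} of $D_{g,A}$ is the class of its kernel in the Grothendieck group of modules, modulo split modules. We call $D_{g,A}$ \emph{minimal} if its kernel has the least dimension among the modules in this class.
\end{definition}

\begin{lemma}\label{lem:index}
The index is independent of $(g,A)$. If $\cS(\ker D_{g,A})=0$, then $D_{g,A}$ is minimal.
\end{lemma}

\begin{proof}
If $\delta>0$ is not an eigenvalue, the sum of the eigenspaces with $|\lambda|<\delta$ has locally constant isomorphism type. Its part with $\lambda\neq0$ is split by the sign of $D_{g,A}$. This proves the first assertion.

For an irreducible module $I$, let $\bar I$ be the same representation with the grading reversed. Then $I\oplus\bar I$ is split. If $b$ splits a module containing $I$, then $I+bI$ is either $I$ or a copy of $I\oplus\bar I$, and its orthogonal complement is split. So split modules are exactly the sums of split irreducibles and of pairs $I\oplus\bar I$.

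The index therefore determines the difference of the multiplicities of $I$ and $\bar I$ when $I\not\cong\bar I$. It also determines the parity of the multiplicity of $I$ when $I\cong\bar I$ is not split. If $\cS(\cH)=0$, then $\cH$ has no nonzero split submodule, and its multiplicities are the smallest ones compatible with these data.
\end{proof}

Composing an involution in $\cS(\cH)$ with the grading gives one more Clifford generator, so this is the usual Clifford index \cite{ABS,LM}. Suppose that $M$ is spin and that $G\subset U(N)$ acts irreducibly on $\C^N=\R^r$. Then $W$ is a sum of copies of the complex twisted spinor bundle. For complex, real and quaternionic type, $\cB'$ is $\C$, $M_2(\R)$ and $\mathbf H$ respectively, and the index lies in $K_n$, $KO_n$ and $KO_{n+4}$ of a point. By the table of irreducible Clifford modules, minimality then means $h(g,A)=h_{\min}$.

We say that the holonomy of $A$ \emph{spans} $\cB$ if the preimage in $G$ of the holonomy group does. Here is the general form of our result.

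\begin{theorem}\label{thm:main}
\textup{(a)} If the holonomy of $A$ spans $\cB$, then $D_{g,A}$ is minimal for an open and dense set of metrics $g$.

\textup{(b)} Suppose that $G/\{\pm1\}$ is connected and that $\fg$ annihilates no nonzero vector of $\R^r$. Then for every $g$, the operator $D_{g,A}$ is minimal for an open and dense set of connections $A$. Every connection is a limit of such connections that agree with it outside any prescribed nonempty open set.
\end{theorem}

Topologies are $C^\infty$ throughout. The hypothesis in (a) can always be arranged, by reducing $P$ to the closure of the holonomy group. This gives Theorem \ref{thm:metric}. Theorem \ref{thm:connection} follows from (b), with $G$ generated by $-1$ and the image of the representation. The last hypothesis in (b) excludes only summands on which the connection has no effect.

\section{Families of metrics and connections}\label{sec:families}

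Fix $(g,A)$ and write $D=D_{g,A}$ and $\cH=\ker D$. Let $\Pi$ be the orthogonal projection onto $\cH$. Let $R$ be the inverse of $D$ on $\cH^\perp$, extended by zero on $\cH$. We write $\gamma$ for Clifford multiplication.

We identify the spinors of any other metric $g'$ with those of $g$ as in \cite{BG}, and multiply by the square root of the ratio of the volume forms. All the operators $D_{g',A'}$ are then self-adjoint on one Hilbert space. Their coefficients at a point are analytic functions of the $1$-jet of $g'$ and of $A'$ at that point. The derivatives of $g'$ occur only in the term of order zero, which is affine in them. The first variations in the directions $\dot g$ and $\dot A$ are
\begin{equation}\label{eq:first}
-\frac12\sum_{a,b}\dot g_{ab}\,\gamma(e_a)\nabla_{e_b}-\frac14\gamma(\operatorname{div}\dot g)
\qquad\text{and}\qquad
\sum_a\gamma(e_a)\otimes\dot A(e_a).
\end{equation}
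Here $(e_a)$ is an orthonormal frame and $(\operatorname{div}\dot g)_a=\sum_b\nabla_b\dot g_{ab}$. The first expression is the formula of \cite{BG}, whose term in $d\tr\dot g$ is cancelled by the volume factor.

Let $V:H^1\to L^2$ have small norm. The equation $(D+V)\psi=0$ is equivalent to the pair $(1+RV)\psi=\Pi\psi$, $\Pi V\psi=0$. Hence
\begin{equation}\label{eq:schur}
\ker(D+V)\cong\ker S(V),\qquad S(V)=\sum_{j\geq0}(-1)^j\,\Pi V(RV)^j\Pi:\cH\to\cH .
\end{equation}

\begin{lemma}\label{lem:segment}
The function $\dim\ker D_{g,A}$ is upper semicontinuous. On a compact line segment of metrics or of connections, it equals its minimum over the segment at all but finitely many points.
\end{lemma}

\begin{proof}
Semicontinuity follows from \eqref{eq:schur}. Near any point of the segment, $S$ is an analytic matrix function of one variable, so its rank is constant in a punctured neighbourhood. Now use the compactness and connectedness of the segment.
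\end{proof}

Fix a coordinate ball $U$ and a section of $Q$ over it. We treat two cases in parallel, distinguished by a number $\nu$.
\begin{itemize}
\item In the \emph{connection case}, $\nu=0$, we vary $A$.
\item In the \emph{metric case}, $\nu=1$, we vary $g$. Here we assume that $A$ is flat on $U$ and that our section lifts a parallel section of $P$. Over $U$, the operator $D$ and its variations then act on the factor $\Cl$ alone.
\end{itemize}

Given variations $u_1,\dots,u_k$ with compact support in $U$, let $D(t)$ be the operator obtained by adding $\sum t_ju_j$ to $A$ or to $g$. We say that the kernel \emph{persists over $U$} if, for every such finite family, $\dim\ker D(t)=\dim\cH$ for all small $t$.

For a nonempty $I\subset\{1,\dots,k\}$, let $V_I$ be the mixed derivative of $D(t)$ at $0$, taken once in each $t_j$ with $j\in I$. Put
\begin{equation}\label{eq:C}
C(u_1,\dots,u_k)=\sum_{\pi=(I_1,\dots,I_l)}(-1)^{l-1}\,V_{I_1}RV_{I_2}R\cdots RV_{I_l},
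\end{equation}
where the sum is over the ordered partitions of $\{1,\dots,k\}$ into nonempty sets. Then
\begin{equation}\label{eq:mixed}
\partial_{t_1}\cdots\partial_{t_k}S(D(t)-D)\big|_{t=0}=\Pi\,C(u_1,\dots,u_k)\,\Pi .
\end{equation}
If the kernel persists, this vanishes by \eqref{eq:schur}. By multilinearity it then vanishes for complex $u_j$ as well.

We now choose the variations. A set of \emph{test data} consists of:
\begin{itemize}
\item an integer $k\geq2$ and a real function $\chi\in C_c^\infty(U)$;
\item nonzero constant real covectors $\eps_1,\dots,\eps_k$;
\item elements $X_1,\dots,X_k\in\fg$ in the connection case, while $X_j=1$ in the metric case;
\item constant real covectors $\xi_1,\dots,\xi_k$ with sum zero, such that $\xi_J:=\sum_{j\in J}\xi_j$ is nonzero for every nonempty proper subset $J$.
\end{itemize}
Let $C(\tau)$ be the operator \eqref{eq:C} for
\[
u_j=\chi e^{i\tau\xi_j\cdot x}\,\eps_j\otimes X_j\quad(\nu=0),\qquad
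u_j=\chi e^{i\tau\xi_j\cdot x}\,\eps_j\otimes\eps_j\quad(\nu=1).
\]
Put $\eta_j=\xi_{j+1}+\dots+\xi_k$. Then $\eta_0=\eta_k=0$, and $\eta=(\eta_1,\dots,\eta_{k-1})$ ranges over a dense open subset of $(\R^n)^{k-1}$.

Write $q(\xi)=\langle\xi,\xi\rangle$ for the metric at $x$. The inner product, $\gamma$ and the transpose $T\mapsto T^{\mathsf t}$ are always extended complex-linearly.

We say that operators $T(\tau)$ have an \emph{expansion of order $d$} if
\[
T(\tau)\sim\sum_{j\geq0}\tau^{d-j}L_j\qquad(\tau\to\infty),
\]
where $L_j$ is a differential operator on $U$ of order at most $j$. This means that, after cutting off on both sides inside $U$, the remainder after $N$ terms is $O(\tau^{d-N})$ as a map $H^{s'}\to H^s$, for all $s,N\geq0$ and some $s'=s'(s,N)$. The \emph{symbol} of the expansion is the formal series in a covector $\zeta$ whose term of degree $j$ is the order $j$ symbol of $L_j$, with $-i\partial$ replaced by $\zeta$. Under composition, orders add and symbols multiply.

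\begin{prop}\label{prop:expansion}
The operators $C(\tau)$ have an expansion of order $\nu k-k+1$. Its coefficients $L_j$ are supported in the support of $\chi$, and in the metric case they act on the factor $\Cl$ alone. Its symbol is the Taylor series at $\zeta=0$ of $\chi^ks$, where $s=\sum_\pi(-1)^{l-1}s_\pi$ is independent of $\chi$ and has the following properties.
\begin{enumerate}
\item At each $x$, the function $s_\pi$ is a polynomial in $(\eta,\zeta)$ divided by $\prod_{a=1}^{l-1}q(\xi_{J_a}+\zeta)$, where $J_a=I_{a+1}\cup\dots\cup I_l$.
\item For $\pi=(\{1\},\dots,\{k\})$, it is
\[
s_+(\zeta)=c\;v_1\frac{\gamma(\eta_1+\zeta)}{q(\eta_1+\zeta)}\,v_2\cdots\frac{\gamma(\eta_{k-1}+\zeta)}{q(\eta_{k-1}+\zeta)}\,v_k,
\]
where $c\neq0$ is a constant and $v_j=\langle\eps_j,\eta_{j-1}+\eta_j+2\zeta\rangle^\nu\,\gamma(\eps_j)\otimes X_j$.
\item For $\pi=(\{k\},\dots,\{1\})$, it is $s_-(\zeta)=s_+(-\zeta)^{\mathsf t}$.
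\end{enumerate}
If the kernel persists over $U$, then $\Pi L_j\Pi=0$ for all $j$ and all test data.
\end{prop}

\begin{proof}
The operator $R$ is classical pseudodifferential of order $-1$, with principal symbol $i\gamma(\xi)/q(\xi)$. The homogeneous terms of its full symbol $\rho$ over $U$ are determined by $D|_U$. For a real covector $\theta\neq0$ we have the standard expansion \cite{Ho}
\[
e^{-i\tau\theta\cdot x}Re^{i\tau\theta\cdot x}\sim\sum_\beta\frac1{\beta!}(\partial_\xi^\beta\rho)(x,\tau\theta)(-i\partial)^\beta ,
\]
to which smoothing operators contribute $O(\tau^{-\infty})$. This is an expansion of order $-1$, with symbol $i\gamma(\theta+\zeta)/q(\theta+\zeta)$.

In the metric case, the form of the coefficients of $D(t)$ gives, for any $\theta$,
\[
e^{-i\tau(\theta+\xi_I)\cdot x}\,V_I\,e^{i\tau\theta\cdot x}=\tau T_0+T_1,
\]
with $T_0$ of order zero and $T_1$ of order at most one. Its symbol is $\chi^{|I|}$ times a linear function of $(\xi_1,\dots,\xi_k,\theta+\zeta)$. Derivatives of $\chi$ enter only the part of $T_1$ of order zero. For $I=\{j\}$ the symbol is, by \eqref{eq:first},
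\[
-\tfrac i4\,\chi\,\langle\eps_j,2\theta+\xi_j+2\zeta\rangle\,\gamma(\eps_j).
\]
In the connection case $V_I=0$ for $|I|\geq2$, and for $I=\{j\}$ the conjugated operator is multiplication by $\chi\gamma(\eps_j)\otimes X_j$.

Insert exponentials between the factors of \eqref{eq:C}. The $a$-th factor $R$ is conjugated with $\theta=\xi_{J_a}\neq0$, and no exponential is left over because $\sum\xi_j=0$. This gives the expansion, together with (1) and (2).

For the reversed partition, the factors occur in the opposite order and each $\eta_j$ is replaced by $-\eta_j$. Since $\gamma(\xi)^{\mathsf t}=-\gamma(\xi)$ and $(\gamma(\eps_j)\otimes X_j)^{\mathsf t}=(-1)^\nu\gamma(\eps_j)\otimes X_j$, we get (3).

Finally, persistence gives $\Pi C(\tau)\Pi=0$ for all $\tau$. As $\cH$ consists of smooth sections, every coefficient $\Pi L_j\Pi$ vanishes.
\end{proof}

\section{Nullspace of $D_{g,A}$}\label{sec:nullspace}

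We shall derive Theorem \ref{thm:main} from the next statement.

\begin{prop}\label{prop:key}
Assume one of the following.
\begin{enumerate}
\item[(a)] We are in the metric case, and $U$ lies in a connected open set $N$ such that $A|_N$ is flat and its holonomy spans $\cB$.
\item[(b)] We are in the connection case, and $G$ is as in Theorem \textup{\ref{thm:main}(b)}.
\end{enumerate}
If the kernel persists over $U$, then $\cS(\cH)=0$.
\end{prop}

The derivation, which includes the removal of the flatness assumption, is given in Claim \ref{claim:implies}. We begin with the local part of the proof.

In the connection case, assume (b) and put $\cB_0=\cB$. In the metric case, put $\cB_0=\R$ and regard $D$ and the $L_j$ as operators on $\Cl$-valued functions on $U$. Differential operators act on the first variable of a kernel.

\begin{lemma}\label{lem:local}
Let $\kappa:U\times U\to\Cl^1\otimes\cB_0$ be smooth, with $D\kappa=0$ and $\kappa(x,y)^{\mathsf t}=\kappa(y,x)$. Suppose that
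\begin{equation}\label{eq:trace}
\int_U\tr\,(L_j\kappa)(x,x)\,dv_g(x)=0
\end{equation}
for all $j$ and all test data. Then for every $y\in U$, the function $\kappa(\cdot,y)$ vanishes to infinite order at $y$.
\end{lemma}

\noindent{\bf Proof of Lemma \ref{lem:local}.}
Suppose not. Let $m\geq0$ be the least order of an $x$-derivative of $\kappa$ that is nonzero somewhere on the diagonal. Then
\[
\kappa(x,y)=\Phi_y(x-y)+O(|x-y|^{m+1}),
\]
where $\Phi_y$ is a homogeneous polynomial of degree $m$, and $\Phi:=\Phi_{x_0}\neq0$ for some $x_0$. We identify vectors and covectors using the metric at $x_0$. The symmetry of $\kappa$ gives $\Phi^{\mathsf t}=(-1)^m\Phi$. The lowest order part of $D\kappa=0$ says that $\Phi$ solves the constant coefficient Dirac equation, so $\Phi$ is harmonic.

\smallskip
\emph{Step 1: a rational identity.} Take $j=m$ in \eqref{eq:trace}. Only the terms of order $m$ in $L_m$ contribute. Writing $\Phi_x(w)=\sum_\beta\Phi_{x,\beta}w^\beta$, we find that the integrand is
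\[
(-i)^m\chi^k\sum_{|\beta|=m}\tr\big(\Phi_{x,\beta}\,\partial_\zeta^\beta s\big)\big|_{\zeta=0}.
\]
Since $\chi$ is arbitrary, at $x_0$ we obtain
\begin{equation}\label{eq:rational}
\sum_\pi(-1)^{l-1}F_\pi(\eta)=0,\qquad F_\pi=\tr\big(\Phi(\partial_\zeta)s_\pi\big)\big|_{\zeta=0}.
\end{equation}
The $F_\pi$ are rational, so this holds for complex $\eta$ too. Proposition \ref{prop:expansion}(3) and $\Phi^{\mathsf t}=(-1)^m\Phi$ give $F_-=F_+$.

\smallskip
\emph{Step 2: the highest pole.} Put $q_j=q(\eta_j)$, and let $Y\subset(\C^n)^{k-1}$ be defined by $q_1=\dots=q_{k-1}=0$. This variety is irreducible, because the null cone is irreducible for $n\geq3$. For a nonempty proper subset $J$ we have
\[
\xi_J=\sum_{j=1}^{k-1}\big(1_J(j+1)-1_J(j)\big)\eta_j .
\]
If $J$ is an initial or a final segment of $\{1,\dots,k\}$, then $\xi_J=\pm\eta_j$ for some $j$. Otherwise at least two coefficients are nonzero, and $q(\xi_J)$ does not vanish identically on $Y$.

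Let $Y^\circ\subset Y$ be the set on which these latter $q(\xi_J)$, the vectors $\eta_1,\dots,\eta_{k-1}$, and the $k$ numbers $\langle\eps_j,\eta_{j-1}+\eta_j\rangle$ are all nonzero. By irreducibility, $Y^\circ$ is dense in $Y$.

Fix $\eta^0\in Y^\circ$ and nonzero complex numbers $z_1,\dots,z_{k-1}$. As $dq\neq0$ at each $\eta_j^0$, there is a curve $\eta(\sigma)$ with $\eta(0)=\eta^0$ along which $q_j=\sigma z_j$.

The sets $J_a$ attached to a partition $\pi$ are nested, and a proper initial segment is never nested with a proper final segment. So $k-1$ of them can be initial or final segments only when $\pi$ is one of the two partitions giving $F_\pm$. For every other $\pi$, at most $k-2$ factors in the denominator of $s_\pi$ vanish at $(\eta^0,0)$. After $m$ differentiations this gives
\[
F_\pi(\eta(\sigma))=O(|\sigma|^{-(k-2)-m}).
\]

In $s_+$ we expand
\[
\frac1{q(\eta_j+\zeta)}=\sum_{\mu_j\geq0}\frac{(-2\langle\eta_j,\zeta\rangle-q(\zeta))^{\mu_j}}{q_j^{1+\mu_j}} .
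\]
This gives $F_+=\sum_{|\mu|\leq m}N_\mu(\eta)\prod_jq_j^{-1-\mu_j}$ with polynomials $N_\mu$. Multiply \eqref{eq:rational} by $\sigma^{k-1+m}$ and let $\sigma\to0$. We obtain
\[
2\sum_{|\mu|=m}N_\mu(\eta^0)\prod_jz_j^{-1-\mu_j}=0 .
\]
The $z_j$ are arbitrary, so $N_\mu(\eta^0)=0$ whenever $|\mu|=m$.

For $\mu=(m,0,\dots,0)$, all $m$ derivatives must fall on $\langle\eta_1,\zeta\rangle^m$, and $\Phi(\partial_\zeta)\langle\eta_1,\zeta\rangle^m=m!\,\Phi(\eta_1)$. Dropping the scalar factors, which are nonzero on $Y^\circ$, we are left with
\begin{equation}\label{eq:chain}
\tr\Big(\Phi(\eta_1)\,\big[\gamma(\eps_1)\gamma(\eta_1)\gamma(\eps_2)\cdots\gamma(\eta_{k-1})\gamma(\eps_k)\otimes X_1\cdots X_k\big]\Big)=0 .
\end{equation}
By continuity, this holds on all of $Y$.

\smallskip
\emph{Step 3: Clifford algebra.} Equation \eqref{eq:chain} is linear in each $\eps_j$ and in each of $\eta_2,\dots,\eta_{k-1}$. Null vectors span $\C^n$, so all these vectors may be taken arbitrary in $\C^n$. Once $2k-3\geq n$, the products of $2k-3$ vectors span $\Cl^1_\C$.

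The products $X_1\cdots X_k$, over all such $k$, span $\cB_0$. This is clear in the metric case. In the connection case, the sum of the squares of a basis of $\fg$ is negative definite, so the identity is a polynomial in this sum without constant term. Hence arbitrarily long products span the unital algebra generated by $\fg$. That algebra is $\cB$, since $G/\{\pm1\}$ is connected.

Let $w\neq0$ be a null vector. We have shown that $\Phi(w)$ is trace-orthogonal to $\mathcal W\otimes\cB_0$, where
\[
\mathcal W=\mathrm{span}\{\gamma(\eps)\gamma(w)a:\ \eps\in\C^n,\ a\in\Cl^1_\C\}.
\]
As $n\geq3$, there is a real unit vector $e$ orthogonal to $w$. Then $\gamma(e)\gamma(w)\gamma(e)=\gamma(w)$, so $\mathcal W$ contains $\gamma(w)\Cl^0_\C$, and in particular $\gamma(w)\gamma(\bar w)\Cl^1_\C$. It also contains $\gamma(\bar w)\gamma(w)\Cl^1_\C$. Since
\[
\gamma(w)\gamma(\bar w)+\gamma(\bar w)\gamma(w)=-2\langle w,\bar w\rangle\neq0,
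\]
we get $\mathcal W=\Cl^1_\C$.

The trace form is nondegenerate on $\Cl^1\otimes\cB_0$, because this space is closed under transposition. Therefore $\Phi$ vanishes on the null cone, and its entries are divisible by $q$. A harmonic polynomial divisible by $q$ is zero. This contradicts $\Phi\neq0$.
\qed

\medskip
\noindent{\bf Proof of Proposition \ref{prop:key}.}
Let $b\in\cS(\cH)$, extended by zero on $\cH^\perp$, and let $K(x,y)$ be its smooth kernel. Then $DK=0$ and $K(x,y)^{\mathsf t}=K(y,x)$. Since $b$ is odd and commutes with $\cA$, the kernel takes values in $\Cl^1\otimes\cB$ over $U\times U$. By Proposition \ref{prop:expansion},
\begin{equation}\label{eq:traceK}
\int_U\tr\,(L_jK)(x,x)\,dv_g=\Tr(L_jb)=\Tr(\Pi L_j\Pi\,b)=0 .
\end{equation}
It suffices to show that $K=0$ on $U\times U$. Unique continuation in each variable then gives $b=0$.

In case (b), this follows from Lemma \ref{lem:local} with $\kappa=K$, and from Aronszajn's theorem.

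In case (a), let $\tr_r$ denote the partial trace over $\R^r$, and put $\kappa=\tr_rK$. The $L_j$ act on $\Cl$ alone, so \eqref{eq:traceK} is \eqref{eq:trace}. By Lemma \ref{lem:local}, $\kappa(\cdot,y)$ vanishes to infinite order at $y$, for each $y\in U$.

Choose a lift of $U$ to the universal cover $\wt N$ of $N$. Our parallel section of $P$ extends over $\wt N$. It determines a spin structure on $\wt N$, and identifies $D$ there with $r$ copies of the untwisted operator. So $\tr_rK(\cdot,y)$ is defined on all of $\wt N$ and solves the untwisted Dirac equation. By Aronszajn's theorem it vanishes identically.

On the other lifts of $U$, the parallel section differs from the original one by the holonomy of $A|_N$. Thus
\[
\tr_r\big((1\otimes T)K(x,y)\big)=0\qquad(x,y\in U)
\]
for every $T\in G$ lying over that holonomy group. These $T$ span $\cB$, and $K(x,y)\in\Cl^1\otimes\cB$. Hence $K(x,y)=0$.
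\qed

\medskip
To reach connections that are nowhere flat we use diffeomorphisms. Put
\[
\mu(A)=\min_g\dim\ker D_{g,A}.
\]

\begin{lemma}\label{lem:flatten}
Suppose that the holonomy of $A$ spans $\cB$. Then there are a connection $A'$ on $P$ and a connected open set $N$ such that $A'|_N$ is flat, its holonomy spans $\cB$, and $\mu(A)\leq\mu(A')$.
\end{lemma}

\begin{proof}
We first describe a collapsing operation. Let $Z\subset M$ be a closed submanifold of dimension at most one. Choose a smooth nondecreasing function $\vartheta$ with $\vartheta(a)=0$ for $a\leq1$ and $\vartheta(a)=a$ for $a\geq2$. For small $\delta$ and $t\in[0,1]$, define $f_t:M\to M$ on the tube of radius $2\delta$ around $Z$ by
\[
f_t(\exp v)=\exp\Big(\big((1-t)|v|+t\delta\,\vartheta(|v|/\delta)\big)\frac v{|v|}\Big),
\]
and let it be the identity on $Z$ and outside the tube. For $t<1$ the map $f_t$ is a diffeomorphism, while $f_1$ maps the tube of radius $\delta$ into $Z$.

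Parallel transport along the curves $t\mapsto f_t(x)$ lifts $f_t$ to bundle maps $F_t:P\to P$. The connections $A_t=F_t^*A$ depend smoothly on $t\in[0,1]$. The connection $A_1$ is flat on the tube of radius $\delta$, since $df_1$ has rank at most one there. It is also flat on the preimage of any open set on which $A$ is flat.

For $t<1$, the automorphisms $(df_t,F_t)$ of $\mathrm{Fr}^+\times_MP$ form a path starting at the identity, so they lift to the double cover. Thus $D_{f_t^*g,A_t}$ is conjugate to $D_{g,A}$, and $\mu(A_t)=\mu(A)$. Semicontinuity at a metric realizing $\mu(A_1)$ now gives $\mu(A)\leq\mu(A_1)$.

We apply the operation twice. Choose smooth loops $\ell_1,\dots,\ell_d$ at a point $p$ whose holonomies lift to a basis of $\cB$. This property survives small changes of the holonomies.

First take $Z=\{p\}$. The holonomy of $A_1$ along $\ell_j$ is that of $A$ along $f_1\circ\ell_j$. The maps $f_1$ are uniformly Lipschitz as $\delta\to0$, and $f_1\circ\ell_j\to\ell_j$ in $W^{1,1}$. So for small $\delta$ the holonomies of $A_1$ along the $\ell_j$ still give a basis. Moreover, $A_1$ is flat on a ball $B$ around $p$. Let $B'$ be the concentric ball of half the radius.

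Since $n\geq3$, we can approximate the $\ell_j$ in $C^1$ by disjoint embedded circles that miss $p$. Join $p$ to their initial points by short segments in $B'$. This gives based loops $\ell_j'$ whose $A_1$-holonomies still give a basis.

Now apply the operation to $A_1$, with $Z$ the union of the circles, and call the result $A'$. Take the tubes so thin that $p$ lies outside them and the collapsing map sends $B'$ into $B$. Then $A'$ is flat on the union $N$ of $B'$ and the inner tubes, which is connected and contains the $\ell_j'$. The collapse fixes the circles, and moves the joining segments inside $B$ with their endpoints fixed. So $A'$ and $A_1$ have the same holonomy along each $\ell'_j$.
\end{proof}

\begin{claim}\label{claim:implies}
Theorem \ref{thm:main} follows from Proposition \ref{prop:key}.
\end{claim}

\noindent{\bf Proof of Claim \ref{claim:implies}.}
Minimality is an open condition, by Lemmas \ref{lem:index} and \ref{lem:segment}.

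For (a), take $A'$ and $N$ from Lemma \ref{lem:flatten}, and a metric $g'$ realizing $\mu(A')$. By semicontinuity, the kernel of $D_{g',A'}$ persists over any ball in $N$. So $D_{g',A'}$ is minimal, by Proposition \ref{prop:key} and Lemma \ref{lem:index}. The index does not depend on the connection, and $\mu(A)\leq\mu(A')$. Hence $D_{g_1,A}$ is minimal for some metric $g_1$. Lemma \ref{lem:segment}, applied to the segment from an arbitrary metric to $g_1$, gives density.

For (b), fix $g$, a connection $A_0$ and a ball $U$ in the prescribed open set. Among the connections $A$ for which $A-A_0$ has compact support in $U$, choose one with the smallest kernel. Its kernel persists over $U$, so $D_{g,A}$ is minimal. Now apply Lemma \ref{lem:segment} to the segment from $A_0$ to $A$.

This proves Theorem \ref{thm:main}, and with it Theorems \ref{thm:metric} and \ref{thm:connection}.
\qed

\section{Harmonic spinors on coverings}\label{sec:covers}

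Let $M$ be spin, and take $r=1$ and $G=\{\pm1\}$. In this section $D$ denotes the lifted operator on $\wt M$, and $\cH$ and $\Pi$ denote its $L^2$ kernel and the projection onto it. We complexify whenever we take dimensions. Variations and differential operators on $M$ are lifted without change of notation.

We use the standard properties of the trace $\Tr_\Gamma$ and the dimension $\dim_\Gamma$, for which see \cite{At,Lu1}. The spectral projections of $D$ for bounded sets have finite trace. The trace of a $\Gamma$-trace class operator with smooth kernel is the integral of the pointwise trace over a fundamental domain.

For a bounded equivariant operator $T$, let $\rk T$ be the $\Gamma$-dimension of the closure of its image. This rank is subadditive, and it vanishes only for $T=0$. It is lower semicontinuous in the norm topology, because for each $\epsilon>0$ an operator close to $T$ is injective on the spectral subspace $\{|T|\geq\epsilon\}$.

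Let $\cS(\cH)$ now consist of the bounded odd symmetric operators on $\cH$ that commute with $\Gamma$ and with right Clifford multiplication. Put $d(g)=\dim_\Gamma\cH$.

\begin{prop}\label{prop:covers}
The function $d$ is upper semicontinuous. If it is continuous at $g$, then $\cS(\cH)=0$.
\end{prop}

\noindent{\bf Proof of Proposition \ref{prop:covers}.}
We create a spectral gap by a modification of small rank. For $\delta>0$, let $E_\delta$ be the spectral projection of $D$ for $\{0<|\lambda|<\delta\}$, and put $e(\delta)=\Tr_\Gamma E_\delta$. Then $e(\delta)\to0$ as $\delta\to0$. The operator
\[
D_\delta=D(1-E_\delta)+E_\delta
\]
has kernel $\cH$, and has a bounded inverse $R_\delta$ on $\cH^\perp$. Define $S_\delta$ and $C_\delta$ by \eqref{eq:schur} and \eqref{eq:C}, with $R_\delta$ in place of $R$.

Let $g'$ be close to $g$, depending on $\delta$, and let $D+V$ be its Dirac operator. The kernel of $D_\delta+V$ contains $\ker(D+V)\cap\ker E_\delta$, so it has dimension at least $d(g')-e(\delta)$. By \eqref{eq:schur},
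\begin{equation}\label{eq:rank}
0\leq\rk S_\delta(V)\leq d(g)-d(g')+e(\delta).
\end{equation}
This proves semicontinuity.

Suppose that $d$ is continuous at $g$, and fix a coordinate ball $U\subset M$ and test data. The derivative \eqref{eq:mixed} is a norm limit of difference quotients, each involving $2^k$ values of $S_\delta$. By \eqref{eq:rank}, its rank is at most $2^ke(\delta)$ for real variations. Splitting each $u_j$ into real and imaginary parts, we get
\begin{equation}\label{eq:rankC}
\rk\big(\Pi C_\delta(\tau)\Pi\big)\leq4^ke(\delta)\qquad\text{for all }\tau .
\end{equation}

Let $R_0$ be the lift of a parametrix on $M$ whose kernel is supported near the diagonal, as in \cite{At}. Both $1-DR_0$ and $R_\delta D-1$ are bounded from $H^{-s}(\wt M)$ to $H^s(\wt M)$ for every $s$; the second is a bounded compactly supported function of $D$. So the same is true of
\[
R_\delta-R_0=R_\delta(1-DR_0)+(R_\delta D-1)R_0 .
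\]
Over $U\times\Gamma$, therefore, $R_\delta$ acts by the same local parametrix on every sheet, up to a smoothing error in this sense. The proof of Proposition \ref{prop:expansion} applies unchanged. Since $\Pi$ maps $L^2$ boundedly into every $H^s$, it gives
\[
\Pi C_\delta(\tau)\Pi\sim\sum_j\tau^{1-j}\,\Pi L_j\Pi
\]
in operator norm. Here the $L_j$ are the lifts of the operators of Section \ref{sec:families}, and \emph{they do not depend on $\delta$}.

If $\Pi L_a\Pi=0$ for all $a<j$, then $\Pi L_j\Pi$ is the norm limit of $\tau^{j-1}\Pi C_\delta(\tau)\Pi$. By \eqref{eq:rankC} its rank is at most $4^ke(\delta)$ for every $\delta$, so it is zero. By induction, $\Pi L_j\Pi=0$ for all $j$.

Let $b\in\cS(\cH)$. Since $b=\Pi b\Pi$, it has a smooth kernel $K$ on $\wt M\times\wt M$, and
\[
\Tr_\Gamma(L_jb)=\Tr_\Gamma(\Pi L_j\Pi\,b)=0 .
\]
This is \eqref{eq:trace} for the restriction $\kappa$ of $K$ to the square of one lift of $U$. Lemma \ref{lem:local} and unique continuation on the connected manifold $\wt M$ give $K=0$.
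\qed

\medskip
\noindent{\bf Proof of Theorem \ref{thm:L2}.}
The points of continuity of a semicontinuous function form a residual set. So we may assume that $\cS(\cH)=0$.

Let $\cE$ be the graded algebra of bounded operators on $\cH_\C$ that commute with $\Gamma$ and with right Clifford multiplication. Taking real and imaginary parts of $c+c^{\mathsf t}$, we see that
\begin{equation}\label{eq:skew}
c^{\mathsf t}=-c\qquad\text{for every odd }c\in\cE .
\end{equation}
For even $n$ we have $\cH_\C=H_g\otimes\Sigma_n^*$, where $\Sigma_n$ is the complex spin representation. Then $\cE=\mathrm{End}_\Gamma(H_g)$, and its odd elements are those that exchange the two chiral parts $H_g^\pm$. Let $\omega\in\Cl$ be the volume element.

If $n\equiv3\pmod 4$, then $\omega$ is a central, odd, symmetric involution. So \eqref{eq:skew} forces $\cH=0$.

If $n\equiv0\pmod 4$, then left multiplication by $\omega$ is an even symmetric involution in $\cE$ that anticommutes with every odd $c$. By \eqref{eq:skew}, $(\omega c)^{\mathsf t}=-c\omega=\omega c$. Applying \eqref{eq:skew} to $\omega c$ gives $c=0$. Thus there is no nonzero equivariant map $H_g^+\to H_g^-$, and some central projection $z_0$ of the von Neumann algebra of $\Gamma$ acts as $1$ on $H_g^+$ and as $0$ on $H_g^-$.

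The centre-valued form of Atiyah's theorem \cite{Lu2,Sc} states that
\[
\dim_\Gamma zH_g^+-\dim_\Gamma zH_g^-=\tr_\Gamma(z)\,\hat A(M)
\]
for every central projection $z$, where $\tr_\Gamma$ is the canonical trace. Taking $z=z_0$ and $z=1-z_0$, we find that $H_g^+=0$ if $\hat A(M)\leq0$, and $H_g^-=0$ if $\hat A(M)\geq0$. Taking $z=1$ then gives $\dim_\Gamma H_g=|\hat A(M)|$.

Finally, let $n\equiv1,2\pmod4$. By hypothesis, the von Neumann algebra of $\Gamma$ is now a II$_1$ factor. There is an invertible odd element $c\in\cE$. For odd $n$, take $c=\omega$. For even $n$, the spaces $H_g^\pm$ have equal $\Gamma$-dimension, so they are isomorphic as modules over the factor.

For even $a\in\cE$, equation \eqref{eq:skew} applied to $c$ and to $ca$ gives $a^{\mathsf t}=cac^{-1}$. Transposition thus both preserves and reverses products in the even part of $\cE$, which must be commutative. But if $\cH\neq0$, this even part is the relative commutant of a finite-dimensional $*$-algebra in the II$_1$ factor $\mathrm{End}_\Gamma(\cH_\C)$. It is then a direct sum of II$_1$ factors, and is not commutative. Hence $\cH=0$.
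\qed

\subsection{Example: a covering with infinite dihedral group}
Let $B$ be a simply connected closed spin $8$-manifold with $\hat A(B)=1$, and put
\[
M=(B\times S^1)\,\#\,(S^8\times S^1).
\]
Let $\wt M$ be the covering defined by the surjection $\pi_1(M)=\Z*\Z\to\Gamma=\Z_2*\Z_2$. Let $\varrho_\theta:\Gamma\to O(2)$ send the two generators to reflections in lines at angle $\theta/2$.

The representation $\varrho_0$ is the sum of the trivial character and the character that equals $-1$ on both generators. Twisting by the latter changes the spin structure on each circle. The two spin structures on $B\times S^1$ have $\alpha$-invariants $0$ and $1$. Both spin structures on $S^8\times S^1$ have $\alpha$-invariant $0$. So the mod $2$ index twisted by $\varrho_0$ equals $1$, and by homotopy invariance the same holds for every $\varrho_\theta$.

The regular representation of $\Gamma$ is the direct integral of $\varrho_\theta\oplus\varrho_\theta$ over $0<\theta<\pi$. Hence $H_g\neq0$ for every metric $g$, although $\hat A(M)=0$. The hypothesis of Theorem \ref{thm:L2} therefore cannot be weakened to the assumption that $\Gamma$ is infinite.

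We do not know whether Proposition \ref{prop:covers} has an analogue for coefficients in a bundle with an arbitrary fixed connection. Our treatment of such connections uses Lemma \ref{lem:segment}, whose proof needs zero to be isolated in the spectrum.

\end{document}
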